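\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\G}{\mathcal G}
\newcommand{\Cl}{\mathcal C}
\newcommand{\Sv}{\mathcal S}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{A complexity dichotomy for spanning tree probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every linear combination of grove partition functions with a fixed number of nodes is either a combination of minors of the Laplacian or \#P-hard to compute. The intensity of loop-erased random walk, the sandpile density, and the number of spanning unicycles are all \#P-hard, even in a three-layer slab of $\ZZ^3$. On a minor-closed class of graphs, all these quantities are computable in polynomial time if the class omits a shallow vortex grid, and otherwise the hard ones remain hard.
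\end{abstract}

\section{Introduction}

Kenyon and Wilson \cite{KW1,KW4} found formulas for the probability that a random spanning forest connects given vertices in a given pattern, for graphs drawn in a disk and for certain graphs on other surfaces. Panova and Wilson \cite{PW} turned the annular formulas into sums of Pfaffians, and asked about the cost of evaluating them. These formulas give the intensity of loop-erased random walk and the density of the abelian sandpile in the plane. They all depend on an embedding, while Kirchhoff's formulas hold for every graph. We determine which connection probabilities of a fixed number of vertices can be computed efficiently on all graphs, and on which minor-closed classes of graphs the others can be.

Let $\G$ be a finite connected simple graph with vertex set $V$, edge conductances $c_e$, and Laplacian $\Delta$. It has $n\geq1$ distinguished vertices $1,\dots,n$, called \textbf{nodes}. The weight of a subgraph is the product of its conductances, and its \textbf{cycle rank} is its number of edges, minus its number of vertices, plus its number of components. For a partition $\sigma$ of the nodes, let $Z_k[\sigma]$ be the total weight of the spanning subgraphs of cycle rank $k$ in which every component contains a node and the components partition the nodes according to $\sigma$. When $k=0$ these subgraphs are the \textbf{groves} of \cite{KW1}, and we write $Z[\sigma]$ for $Z_0[\sigma]$. A \textbf{statistic} is a finite linear combination
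\[
F=\sum_{k,\sigma}a_k(\sigma)\,Z_k[\sigma]
\]
with rational coefficients. The number $n$ and the coefficients are fixed, and the input is the graph with its nodes. Hardness always refers to polynomial-time Turing reductions.

\subsection{Easy and hard statistics}

We call $F$ \textbf{determinantal} if $a_k=0$ for all $k\geq1$, and $a=a_0$ satisfies
\begin{multline}\label{seven}
a(AB|CD|\rho)+a(AC|BD|\rho)+a(AD|BC|\rho)\\
=a(A|BCD|\rho)+a(B|ACD|\rho)+a(C|ABD|\rho)+a(D|ABC|\rho)
\end{multline}
whenever $A,B,C,D$ are disjoint nonempty sets of nodes and $\rho$ is a partition of the other nodes. Here juxtaposition denotes union.

Let $\Sv$ consist of the graphs that can be drawn in the plane with every crossing on the boundary of the unbounded face of the drawing, together with their minors. We check in section~\ref{sec:sums} that these are the minors of the shallow vortex grids of Thilikos and Wiederrecht \cite{TW}. The class $\Sv$ contains $K_7$ \cite{TW} but not $K_8$ \cite{CX}.

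\begin{theorem}\label{main}
Let $F$ be a statistic and let $\Cl$ be a minor-closed class of graphs.
\begin{enumerate}
\item[(a)] If $F$ is determinantal, then it is a fixed linear combination of minors of $\Delta$, and so is computable in polynomial time on all graphs.
\item[(b)] If $\Sv\not\subseteq\Cl$, then $F$ is computable in polynomial time on graphs in $\Cl$ with positive rational conductances.
\item[(c)] In every other case $F$ is \#P-hard on unweighted graphs in $\Cl$.
\end{enumerate}
\end{theorem}

By a \textbf{slab graph} we mean a finite connected induced subgraph of $\ZZ^2\times\{0,1,2\}$ with unit conductances.

\begin{theorem}\label{slab}
Every statistic that is not determinantal is \#P-hard on slab graphs.
\end{theorem}

Relation \eqref{seven} is the uncrossing rule of \cite{KW1}, and part (a) is essentially contained in that paper. In part (b) the nodes may lie anywhere in the graph, whereas the formulas of \cite{PW} need all but one of them on a single face. Thilikos and Wiederrecht \cite{TW}, using the hardness result of Curticapean and Xia \cite{CX}, showed that the same class $\Sv$ governs the counting of perfect matchings. So, unless \#P-hard problems have polynomial-time algorithms, these spanning tree statistics are tractable on exactly the same minor-closed classes as the dimer model.

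\subsection{Examples}

With at most three nodes there is no relation \eqref{seven} to satisfy, and every $Z[\sigma]$ is determinantal.

With four nodes there is one relation. The differences
\begin{equation}\label{differences}
Z[12|34]-Z[13|24]\qquad\text{and}\qquad Z[12|34]-Z[14|23]
\end{equation}
satisfy it, and are the numerators in Kirchhoff's formula for a voltage difference. But $Z[12|34]$ alone does not. It is computable in polynomial time on graphs with no $K_7$ minor, and is \#P-hard on graphs with no $K_8$ minor.

The same is true of $Z[123|4]$. Kassel, Kenyon, and Wu \cite{KKW} asked whether the corresponding three-point probability of a random two-component forest can be written in terms of the Green's function. Any such formula for general graphs is \#P-hard to evaluate.

A partition occurs in some instance of \eqref{seven} exactly when two of its parts have total size at least four. Hence on general graphs $Z[\sigma]$ is \#P-hard unless $\sigma$ has $1$, $n-1$, or $n$ parts.

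\subsection{Corollaries}

Liu and Chow \cite{LC} and Myrvold \cite{Myr} showed how to count spanning forests with a fixed number of components in polynomial time. For a planar graph, duality then counts the subgraphs that consist of a spanning tree and a fixed number of extra edges. Whether this count is \#P-complete for nonplanar graphs has been an open problem in network reliability \cite{Myr2}. In terms of the Tutte polynomial, the known hardness of evaluating $T(1,y)$ for $y\neq1$ \cite{JVW} does not settle the complexity of a fixed derivative at $y=1$.

\begin{corollary}\label{unicycles}
Fix $k\geq1$. Counting the connected spanning subgraphs with $|V|-1+k$ edges is \#P-complete on slab graphs and on every minor-closed class containing $\Sv$. It takes polynomial time on every other minor-closed class. Computing the expected amount of sand in the stationary abelian sandpile is \#P-hard in the former cases and takes polynomial time in the latter.
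\end{corollary}

\begin{proof}
With a single node, the count is $Z_k[1]$. If this node is the sink, then Merino's theorem \cite{Mer} says that the recurrent sandpiles have generating function
\[
y^{|E|-\deg(1)}\,T(1,y)=y^{|E|-\deg(1)}\sum_k Z_k[1]\,(y-1)^k
\]
by number of grains. So the expected number of grains is $|E|-\deg(1)+Z_1[1]/Z_0[1]$.
\end{proof}

In particular, the planar sandpile density formula of Kassel and Wilson \cite{KaW} has no efficient analogue for subsets of $\ZZ^3$, unless \#P-hard problems have polynomial-time algorithms.

\begin{corollary}\label{lerw}
The probability that loop-erased random walk from $s$ to $r$ visits a given vertex is \#P-hard to compute on slab graphs and on every minor-closed class containing $\Sv$. On every other minor-closed class, and for each fixed $j$, the probability that it visits given vertices $v_1,\dots,v_j$ in that order is computable in polynomial time.
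\end{corollary}

We prove Corollary~\ref{lerw} in section~\ref{sec:final}.

\section{Determinants and diagrams}

\subsection{Minors of the Laplacian}

Let $R$ and $S$ be nonempty sets of nodes of the same size. If every part of $\sigma$ has exactly one element of $R$ and exactly one of $S$, let $s_{R,S}(\sigma)$ be the sign of the resulting bijection from $R$ to $S$. Otherwise let $s_{R,S}(\sigma)=0$. The all-minors matrix-tree theorem \cite{Cha} states that
\begin{equation}\label{allminors}
\det\Delta_{V\setminus R}^{V\setminus S}=\pm\sum_\sigma s_{R,S}(\sigma)\,Z[\sigma]\,,
\end{equation}
where the nodes are listed first and the sign depends only on $R$ and $S$.

\begin{lemma}\label{span}
The functions $s_{R,S}$ span the space of solutions of \eqref{seven}.
\end{lemma}

\begin{proof}
We first check that $s_{R,S}$ is a solution. All seven terms vanish unless $R$ has exactly two elements in $A\cup B\cup C\cup D$, lying in different sets, and likewise for $S$. By symmetry we may suppose that $R$ meets $A$ and $B$, and there are three cases. If $S$ meets $A$ and $B$, the only possible nonzero terms are $AC|BD$, $AD|BC$, $A|BCD$, and $B|ACD$, which are all equal. If $S$ meets $A$ and $C$, they are $AD|BC$ and $A|BCD$, which are equal. If $S$ meets $C$ and $D$, they are $AC|BD$ and $AD|BC$, which are opposite.

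Repeated use of the rule \eqref{seven} rewrites any partition as a linear combination of noncrossing partitions \cite[Theorem~1.2]{KW1}. So it suffices to find one independent function $s_{R,S}$ for each noncrossing partition $\sigma$. Let $R$ and $S$ be the sets of minima and of maxima of the parts of $\sigma$, and put $w(\sigma)=\sum S-\sum R$. If $s_{R,S}(\sigma')\neq0$, then $w(\sigma')\geq w(\sigma)$, with equality only if $\sigma'$ has the same minima and maxima. These two sets determine a noncrossing partition. Thus the chosen functions, restricted to noncrossing partitions, form a triangular matrix with diagonal entries $\pm1$.
\end{proof}

\subsection{An algebra of paths}

We use the description of loop-erased random walk as a loop model with loop weight $-2$ \cite{WF,HS}, written in terms of Brauer diagrams.

A \textbf{diagram} is a product of symbols $x_{uv}=x_{vu}$ (chords) and $\nu_v$ in which no vertex occurs twice. A vertex has degree $1$ if it is the end of a chord, degree $2$ if $\nu_v$ occurs, and degree $0$ otherwise. Vertices of degree $2$ are \textbf{full}. To multiply diagrams we superimpose them. The product is zero if the degrees at some vertex add up to more than $2$. Otherwise each path of chords is replaced by the chord joining its ends, each cycle is replaced by the factor $-2$, and all vertices of total degree $2$ are marked full. For instance,
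\[
x_{uv}x_{vw}=\nu_v x_{uw}\qquad\text{and}\qquad x_{uv}^2=-2\nu_u\nu_v\,.
\]
Linear combinations of diagrams form a commutative associative algebra. For a set $U$ of vertices, the linear map $\int_U$ kills a diagram unless every vertex of $U$ is full, in which case it erases these marks.

Let $M$ be a symmetric matrix indexed by $V$, with principal submatrices $M[U]$. For a pairing $\tau$ of some of the vertices, which we call \textbf{terminals}, define the \textbf{linkage sum}
\[
W(M,\tau)=\sum_P\ \prod_{uv\in P}(-M_{u,v})\,\times\det M[V\setminus V(P)]\,,
\]
where $P$ runs over systems of vertex-disjoint paths joining the pairs of $\tau$. If $\tau$ pairs all the nodes, then $W(\Delta,\tau)=Z[\tau]$, because the determinant counts forests rooted on $P$. This is a polynomial identity, so negative conductances are allowed. Next define
\[
E(M)=\exp\Big(\sum_v M_{v,v}\nu_v-\sum_{u<v}M_{u,v}x_{uv}\Big)
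=\prod_v(1+M_{v,v}\nu_v)\prod_{u<v}\big(1-M_{u,v}x_{uv}-M_{u,v}^2\nu_u\nu_v\big),
\]
so that $E(M+M')=E(M)E(M')$. The terms of the product consist of disjoint paths, cycles, doubled edges, and single vertices, and the last three have the weights that they have in the expansion of a determinant. Therefore, if a diagram has chords $\tau$ and its vertices of positive degree form the set $Y$, then its coefficient in $E(M)$ is $W(M[Y],\tau)$.

For two-component vectors we write $[u,u']=u^1u'^2-u^2u'^1$. The following fact is classical.

\begin{lemma}\label{brackets}
Let $u_1,\dots,u_j$ be vectors of commuting variables. As $\mu$ runs over the loopless noncrossing multigraphs on the points $1,\dots,j$ of a circle, the products $\prod_{ab\in\mu,\,a<b}[u_a,u_b]$ are linearly independent.
\end{lemma}

\begin{proof}
In the lexicographic order that starts with $u_1^1>u_2^1>\cdots>u_j^1$, the leading monomial is $\prod u_a^1u_b^2$. It records how many chords start and end at each point, and $\mu$ is recovered by matching parentheses.
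\end{proof}

Give each vertex a pair $\psi_v=(\psi_v^1,\psi_v^2)$ of anticommuting variables. For any vectors $\alpha,\beta$ of linear forms in these variables, and any $2\times2$ matrix $\phi$, we have
\begin{equation}\label{fermions}
[\alpha,\beta]=[\beta,\alpha],\qquad
[\alpha,\psi_v][\psi_v,\beta]=-\psi_v^1\psi_v^2\,[\alpha,\beta],\qquad
[\psi_v,\phi\psi_v]=(\tr\phi)\,\psi_v^1\psi_v^2\,.
\end{equation}
Hence $\Phi(\nu_v)=\psi_v^1\psi_v^2$ and $\Phi(x_{uv})=-[\psi_u,\psi_v]$ define an algebra homomorphism. It preserves the degree at each vertex, and it carries $\int_U$ to Berezin integration. So its kernel is an ideal that is preserved by each $\int_U$. Since $\Phi(E(M))=\exp\sum_{u,v}M_{u,v}\psi_u^1\psi_v^2$, Gaussian integration gives
\begin{equation}\label{gauss}
\int_U E(M)\equiv\det M[U]\times E(M/U)\pmod{\ker\Phi}
\end{equation}
when $M[U]$ is invertible, where $M/U$ is the Schur complement. The information lost in \eqref{gauss} first appears in the element
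\[
N(a,b,c,d)=x_{ab}x_{cd}+x_{ac}x_{bd}+x_{ad}x_{bc}\,.
\]

\begin{lemma}\label{kernel}
The images under $\Phi$ of the noncrossing perfect matchings of $\{1,\dots,2p\}$ are a basis for the span of the images of all its perfect matchings. On three or fewer vertices $\Phi$ is injective, and on four vertices its kernel is spanned by $N$. Moreover,
\begin{equation}\label{NN}
\int_{c,d}N(a,b,c,d)\,N(c,d,e,f)=2N(a,b,e,f)\,.
\end{equation}
\end{lemma}

\begin{proof}
An expression that is linear in each $\psi_i$ is determined by its values at $\psi_i=\theta_iu_i$, with $\theta_i$ anticommuting and $u_i\in\CC^2$. A matching then becomes $\pm\theta_1\cdots\theta_{2p}$ times a product of brackets. The Pl\"ucker relation says that $\Phi(N)=0$, which lets us remove crossings, and Lemma~\ref{brackets} gives independence.

Since $\Phi$ preserves degrees, we may study its kernel one degree sequence at a time. A diagram with at most one chord is determined by its degrees and has nonzero image. On at most four vertices the only other case is that of three matchings, whose images span two dimensions. Finally, the left side of \eqref{NN} lies in $\ker\Phi$, and its coefficient of $x_{ae}x_{bf}$ is $2$.
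\end{proof}

\section{Hardness}

In section~\ref{sec:star} we realize $N$ by a small network, which already proves hardness on general graphs. In section~\ref{sec:disk} we encode perfect matchings in a planar graph with many nodes, and then reduce the number of nodes to four without leaving $\Sv$. Section~\ref{sec:others} treats the other statistics. We may use negative and variable conductances because of the stretching argument of \cite{JVW}, in the following form.

\begin{lemma}\label{stretch}
Suppose the edges of $\G$ are colored with a bounded number of colors. Given the values of a statistic $F$ on unweighted subdivisions of $\G$, we can find in polynomial time the value of $F$ on $\G$, as a polynomial with one conductance variable per color.
\end{lemma}

\begin{proof}
Replace each edge $e$ by a path of length $\ell_e$ that depends only on its color. A subgraph counted by $Z_k[\sigma]$ omits at most one edge of each path. So $F$ on the subdivision equals $\prod_e\ell_e$ times $F$ on $\G$ with $c_e=1/\ell_e$. Let each length run from $1$ to $|E|+1$ and interpolate.
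\end{proof}

\subsection{The double star}\label{sec:star}

A \textbf{double star} on $a,b,c,d$ consists of two new vertices $z^+$ and $z^-$, where $z^\pm$ is joined to each of $a,b,c,d$ by an edge of conductance $\pm t$.

\begin{lemma}\label{star}
The Laplacian $M$ of a double star satisfies
\[
\int_{z^+,z^-}E(M)=-16t^2+2t^4N(a,b,c,d)\,.
\]
\end{lemma}

\begin{proof}
The diagonal entries at $a,b,c,d$ are zero. Integrating $z^\pm$ gives $\pm4t+t^2Q$, where $Q=\sum_{i<j}x_{ij}-\sum_i\nu_i$ and the indices run over $a,b,c,d$. In $Q^2$ each $\nu_i\nu_j$ has coefficient $-2+2$, and each $\nu_ix_{jl}$ has coefficient $2-2$. Thus $Q^2=2N$.
\end{proof}

The element $N$ is the quartic vertex of the field theory in \cite{WF}. Networks of such vertices also define the Martin invariant of a $4$-regular graph \cite{PY}.

Here is a first application. Let $H$ be a connected graph with $h$ vertices and $m$ edges. Take two copies $v',v''$ of each vertex, and for each edge $uv$ put a double star with $t=1$ on $u',u'',v',v''$. Then for distinct vertices $r$ and $s$,
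\[
Z[r',r''|s',s'']=(-16)^{m-h+1}\,2^{2h-3}\times[\text{\# of Hamiltonian paths from $r$ to $s$ in $H$}]\,.
\]
Indeed, expand $\prod_{uv}(-16+2N(u',u'',v',v''))$. In a contributing term, the edges at which we choose $N$ have degree $1$ at $r$ and $s$ and degree $2$ elsewhere. A cycle of these edges integrates to a scalar in $\ker\Phi$, which is zero. A Hamiltonian path integrates to $2^{h-2}N$ by \eqref{NN}.

\subsection{Perfect matchings in terms of groves}\label{sec:disk}

Let $\tau_p$ be the pairing $1,2|3,4|\cdots|2p-1,2p$.

\begin{lemma}\label{disk}
Let $H$ be a connected graph with $m\geq1$ edges, and let $p=2m$. In polynomial time we can construct a number $\kappa\neq0$ and a graph $\G_1$ embedded in a disk, with nodes $1,\dots,2p$ in order on the boundary and conductances in $\{1,-1,4\}$, such that
\[
Z[\tau_p]=\kappa\times[\text{\rm\# of perfect matchings of $H$}]\,.
\]
\end{lemma}

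\begin{proof}
Let $\xi$ be a combination of diagrams on $\{1,\dots,2p\}$. Take its part of degree $1$ at every node, expand this modulo $\ker\Phi$ in noncrossing matchings, and let $\lambda_p(\xi)$ be the coefficient of $\tau_p$. Inserting a chord between adjacent points keeps a matching noncrossing. So if $\mu$ is any matching of the points other than $i$ and $i+1$, then
\begin{equation}\label{short}
\lambda_p(x_{i,i+1}\,\mu)=\begin{cases}\lambda_{p-1}(\mu)&\text{$i$ odd}\\0&\text{$i$ even,}\end{cases}
\end{equation}
where on the right the points of $\mu$ are renumbered in order.

We first build a graph $\G_0$ that need not be planar. Its vertices are the nodes and the vertices of $H$. The $e$th edge $uv$ of $H$ is assigned the nodes $4e-3,\dots,4e$, which we abbreviate to $1,2,3,4$. We include the path $u,1,2,v$ with conductances $1$ and the path $u,3,4,v$ with conductances $-1$. These contribute nothing to the diagonal of the Laplacian $\Delta_0$ at $u$ and $v$. The part of $E(\Delta_0)$ with degree $1$ at every node is therefore $\prod_e\xi_e$, where
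\begin{align*}
\xi_e&=(x_{12}+x_{u1}x_{2v})(-x_{34}+x_{u3}x_{4v})\\
&=-(1+\nu_u\nu_v)\,x_{12}x_{34}
+\big(x_{12}x_{u3}x_{4v}-x_{34}x_{u1}x_{2v}\big)
+\nu_u\nu_v\big(N(1,2,3,4)-x_{14}x_{23}\big).
\end{align*}
Multiply by any diagram that avoids these four nodes, integrate over $V(H)$, and apply $\lambda_p$. The last term gives zero, by \eqref{short} and because $\Phi(N)=0$. The middle term also gives zero: after we remove $x_{12}$ from its first half and $x_{34}$ from its second half, the renumbered matchings are identical. So we may replace each $\xi_e$ in turn by its first term, which gives
\begin{equation}\label{pm}
\lambda_p\Big(\int_{V(H)}E(\Delta_0)\Big)=(-1)^m\int_{V(H)}\ \prod_{uv\in H}(1+\nu_u\nu_v)\,.
\end{equation}
Since $\nu_v^2=0$, the last integral counts the perfect matchings of $H$.

Now draw $\G_0$ in the disk with straight edges in general position. Replace each edge of conductance $\epsilon=\pm1$ by a path of odd length with conductances $\epsilon,-\epsilon,\dots,\epsilon$. Do this so that each crossing is between two edges of conductance $1$ whose endpoints are new and are involved in no other crossing. On the interior of each path the Laplacian is tridiagonal of even order with zero diagonal, and hence invertible. By the series law, eliminating these vertices restores the original edge.

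Next replace each pair of crossing edges by a wheel on their four endpoints, with spokes of conductance $4$ and rim edges of conductance $-1$. Eliminating the hub creates a complete graph with unit conductances, which cancels the rim and restores the crossing edges.

The resulting graph $\G_1$ is embedded in the disk. If $U$ is its set of new vertices, then $\Delta_1[U]$ is invertible and $\Delta_1/U=\Delta_0$. Only noncrossing pairings occur in $\G_1$, so $Z[\tau_p]=\lambda_p\big(\int_{U\cup V(H)}E(\Delta_1)\big)$. By \eqref{gauss} and \eqref{pm} the lemma holds with $\kappa=(-1)^m\det\Delta_1[U]$.
\end{proof}

Lemmas~\ref{stretch} and~\ref{disk} show why the number of nodes is fixed in Theorem~\ref{main}. When it is part of the input, as in the question of \cite{PW}, the problem is already \#P-hard in a disk.

For a graph $\G$ with four nodes, let $\G^*$ be $\G$ with a double star attached to the nodes. We call $\G$ \textbf{admissible} if $\G^*\in\Sv$. It is clear from the definition that $\Sv$ is closed under subdividing edges and under attaching a tree or a triangle at a vertex. In particular, subdivisions of admissible graphs are admissible. The next construction doubles vertices on the outer face, as in the ring blowups of \cite{CX}.

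\begin{theorem}\label{four}
Computing $Z[12|34]$ is \#P-hard on unweighted admissible graphs.
\end{theorem}

\begin{proof}
Start with $\G_1$, and put a new vertex $w_i$ on the boundary of the disk between $2i-1$ and $2i$, for $1\leq i\leq p$. For $1\leq i<p$, attach a double star to $w_i,2i,2i+1,w_{i+1}$, and let $N_i$ be the corresponding element $N$. Call the resulting graph $\G_2$, and take its four nodes to be $1,w_1,2p,w_p$.

In $\G_2^*$ there are $p$ double stars. Each is attached to four consecutive boundary points, and can be drawn in its own sector outside the disk. Replace its two centers by two paths that run alongside the boundary and cross each other once above each of the four points. Join each point to the nearer path on both sides of its crossing. All crossings are now on the unbounded face, and contracting the paths recovers $\G_2^*$. Thus $\G_2$ is admissible.

By Lemma~\ref{star}, the coefficient of $t^{4(p-1)}$ in $Z[1,w_1|2p,w_p]$ equals the coefficient of $x_{1,w_1}x_{2p,w_p}$ in
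\[
2^{p-1}\sum_\mu Z_{\G_1}[\mu]\int\mu\,N_1\cdots N_{p-1}\,.
\]
Here $\mu$ runs over the noncrossing matchings of $\{1,\dots,2p\}$, and we integrate over $2,\dots,2p-1$ and $w_2,\dots,w_{p-1}$.

The only matching in which every chord has an odd left endpoint is $\tau_p$. Any other $\mu$ therefore has a chord from $2i$ to $2j+1$ with $i\leq j$, and matches the points $2i,\dots,2j+1$ among themselves. Multiply these chords by $N_i\cdots N_j$, and integrate over these points and $w_{i+1},\dots,w_j$. The result lies in $\ker\Phi$ and involves only $w_i$ and $w_{j+1}$, so it is zero by Lemma~\ref{kernel}.

When $\mu=\tau_p$, the factors $N_{i-1}$ and $N_i$ are joined through $w_i$ and through the chord $x_{2i-1,2i}$. By \eqref{NN} the integral is then $2^{p-2}N(1,w_1,2p,w_p)$. The coefficient is thus $2^{2p-3}\kappa$ times the number of perfect matchings of $H$, which is \#P-hard to compute \cite{Val}. Only five conductance values occur, so Lemma~\ref{stretch} completes the proof.
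\end{proof}

\subsection{Other statistics}\label{sec:others}

Let $\mathcal U(\G)$ be the total weight of the \textbf{spanning unicycles} of $\G$, its connected spanning subgraphs with exactly one cycle.

\begin{lemma}\label{U}
For a graph $\G$ with four nodes, the coefficient of $t^4$ in $\mathcal U(\G^*)$ is
\[
\sum_{1\leq i<j\leq4}\det\Delta[V\setminus\{i,j\}]\;-\;4\big(Z[12|34]+Z[13|24]+Z[14|23]\big).
\]
Consequently $\mathcal U$ is \#P-hard on unweighted graphs in $\Sv$.
\end{lemma}

\begin{proof}
In a contributing unicycle, $z^+$ and $z^-$ have nonempty sets of neighbors $P$ and $P'$ with $|P|+|P'|=4$, and these edges contribute the sign $(-1)^{|P'|}$. If $P=P'=\{i,j\}$, they form the cycle, and the remaining edges form a two-component forest of $\G$ separating $i$ from $j$. This gives the first sum.

Otherwise the four edges form a forest, which partitions the nodes into two parts. Call this partition $\pi$. The signed number of choices of $(P,P')$ is $2$ when $\pi$ is a pairing, and $6-4-4=-2$ when $\pi$ has a part of size three. Write this number as $2\epsilon_\pi$, so that $\sum_\pi\epsilon_\pi=-1$.

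The remaining $|V|-2$ edges form a subgraph of $\G$ that is counted either by $Z_0[\sigma]$ with $\sigma$ having two parts, or by $Z_1[\sigma]$ with $\sigma$ having three parts. In the first case the union is connected exactly when $\pi\neq\sigma$. So $Z_0[\sigma]$ has coefficient $2(-1-\epsilon_\sigma)$, which is $-4$ for a pairing and $0$ otherwise. In the second case the union is connected exactly when $\pi$ separates the doubleton of $\sigma$. Two partitions $\pi$ of each sign do so, and the coefficient is $0$.

The hardness follows from Theorem~\ref{four} and Lemma~\ref{stretch}, since by \eqref{allminors} the differences \eqref{differences} are minors of $\Delta$, up to sign.
\end{proof}

\begin{lemma}\label{allhard}
A statistic $F$ that is not determinantal is \#P-hard on unweighted graphs in $\Sv$.
\end{lemma}

\begin{proof}
Both constructions below only attach trees and triangles to a graph in $\Sv$, so they stay in $\Sv$, and Lemma~\ref{stretch} applies to them. In each, $j$ denotes the number of edges of conductance $y$.

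Suppose $a_k(\pi)\neq0$ for some $k\geq1$. Given a connected graph $\G\in\Sv$, give its edges conductance $t$ and call one vertex node $1$. Add the other nodes as new vertices. Join the nodes in each part of $\pi$ by a path, and attach $k-1$ triangles at node $1$, all with conductance $y$. Tie each part not containing $1$ to $\G$ by one edge of conductance $0$. The coefficient of $y^jt^{|V(\G)|}$ in $F$ is $a_k(\pi)\,\mathcal U(\G)$, so Lemma~\ref{U} applies.

Suppose instead that $a_k=0$ for all $k\geq1$. Then for some $A,B,C,D,\rho$, the left side of \eqref{seven} minus the right side is a number $\gamma\neq0$. Given an admissible graph $\G$, identify its nodes with one element from each of $A,B,C,D$, and add the other nodes as new vertices. Join the nodes in each of $A,B,C,D$, and in each part of $\rho$, by a path of conductance $y$. Tie each part of $\rho$ to $\G$ by one edge of conductance $0$. The coefficient of $y^j$ in $F$ is a four-node statistic $F'$ of $\G$, which violates the single four-node relation by $\gamma$. So $F'-\gamma Z[12|34]$ is a combination of minors by Lemma~\ref{span}, and Theorem~\ref{four} applies.
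\end{proof}

\section{Algorithms}

In section~\ref{sec:surface} we recover the linkage sums of a graph on a surface from a Pfaffian. In section~\ref{sec:sums} we glue such graphs together, and in section~\ref{sec:final} we finish the proofs. A matrix is \textbf{supported} on a graph if its nonzero off-diagonal entries correspond to edges.

\subsection{Linkage sums in terms of a Pfaffian}\label{sec:surface}

We use $\SL$ connections as in \cite{Ken,KW4}. The key fact is that different systems of curves give linearly independent functions of the connection, which is known in several forms \cite{Prz,FG}. We prove the form that we need, which allows arcs and nonorientable surfaces. The idea of enumerating polynomially many topological types of path systems is due to Schrijver \cite{Sch}.

\begin{theorem}\label{surface}
Fix $g$ and $p$. If $M$ is a rational symmetric matrix supported on a graph of Euler genus at most $g$, and $\tau$ has at most $p$ pairs, then $W(M,\tau)$ is computable in polynomial time.
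\end{theorem}

\begin{proof}
Linkage sums factor over components, and with no terminals they are determinants. So we may assume that the graph is connected, with terminals $1,\dots,2p$ and $p\geq1$. Find an embedding of minimum Euler genus \cite{Moh}. Its faces are disks. Mark one face at each terminal.

The duals of the edges outside a spanning tree form a connected graph $K$ of cycle rank at most $g$, whose complement is a disk. Repeatedly delete the unmarked leaves of $K$, and then suppress its unmarked vertices of degree two. The complement is still a disk, and $K$ now has $r=O(g+p)$ edges. Cut a small hole around each vertex of $K$. What remains of the surface is a disk with $r$ bands attached, possibly twisted, one across each edge of $K$. All vertices of the graph lie in the disk, and each edge passes through at most one band, once. Extend each terminal across its marked face to a \textbf{marked point} on the boundary of the disk.

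Orient the bands and assign a matrix $\phi_b\in\SL(\CC)$ to each band $b$. Let $\phi_{uv}$ be $\phi_b$, $\phi_b^{-1}$, or the identity, according to whether the edge from $u$ to $v$ passes through $b$ forwards, backwards, or through no band. At each terminal put $\psi_i=\theta_iu_i$, with $\theta_i$ anticommuting and $u_i\in\CC^2$. Let $\mathcal P(\phi,u)$ be the coefficient of $\theta_1\cdots\theta_{2p}\prod_{\text{nonterminal }v}\psi_v^1\psi_v^2$ in
\[
\exp\Big(\sum_vM_{v,v}\psi_v^1\psi_v^2+\sum_{v<w}M_{v,w}[\psi_v,\phi_{vw}\psi_w]\Big).
\]
This is a Pfaffian of order $2|V|-2p$.

A \textbf{curve system} $\Lambda$ consists of disjoint simple closed curves and arcs, with the arcs pairing the marked points. Define
\[
f_\Lambda=\pm\prod_{\text{arcs from $i$ to $j>i$}}[u_i,\phi\,u_j]\prod_{\text{closed curves}}(-\tr\phi)\,,
\]
where each $\phi$ is the product of the matrices along the arc or curve. The sign is that of $\prod(-\theta_i\theta_j)$ relative to $\theta_1\cdots\theta_{2p}$, so it depends only on the pairing. Let $h_\Lambda=(-2)^{\#\text{ closed curves}}$ if the arcs have pairing $\tau$, and let $h_\Lambda=0$ otherwise. By \eqref{fermions}, the exponential expands into paths, cycles, doubled edges, and single vertices just as $E(M)$ does. Hence
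\begin{equation}\label{expansion}
\mathcal P=\sum_\Lambda w_\Lambda f_\Lambda\qquad\text{and}\qquad W(M,\tau)=\sum_\Lambda w_\Lambda h_\Lambda
\end{equation}
with the same coefficients $w_\Lambda$, where each $\Lambda$ passes through bands at most $|E|$ times.

A closed curve inside the disk contributes $-2$ to both $f_\Lambda$ and $h_\Lambda$, so we may delete it and absorb this factor in $w_\Lambda$. If a chord of the disk has both ends at the same end of a band, we can pull an innermost such chord through the band. This reduces the number of passages and changes neither $f_\Lambda$ nor $h_\Lambda$. So \eqref{expansion} also holds as a sum over \textbf{reduced} systems, which have no such curves or chords. A reduced system is determined by its loopless noncrossing multigraph of chords on the $2r+2p$ band ends and marked points. Thus only polynomially many occur, and we can list all the candidates.

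We claim that the functions $f_\Lambda$ of reduced systems are linearly independent. Writing each inverse as an adjugate makes $f_\Lambda$ a homogeneous polynomial in the matrix entries, whose degree is the number of passages through bands. Suppose there is a nontrivial relation on $\SL(\CC)^r$, and let $d$ be the largest degree in it. Every rank-one matrix is a limit of matrices $\varepsilon\phi(\varepsilon)$ with $\phi(\varepsilon)\in\SL(\CC)$ and $\varepsilon\to0$. Multiplying the relation by $\varepsilon^d$ shows that its part of degree $d$ vanishes when all the $\phi_b$ have rank one. Take $\phi_b$ to be the map $z\mapsto[q'_b,z]\,q_b$, whose adjugate is $z\mapsto-[q_b,z]\,q'_b$, and attach the vectors $q_b$ and $q'_b$ to the two ends of the band. Then $f_\Lambda$ becomes, up to sign, the product over its chords of the brackets of the vectors at their ends. This contradicts Lemma~\ref{brackets} and proves the claim.

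Parametrize each $\phi_b$ by three of its entries. Then $\mathcal P$ and the $f_\Lambda$ are Laurent polynomials of polynomial degree in a bounded number of variables, and we can find them by interpolation. The first equation of \eqref{expansion} is now a linear system of polynomial size with a unique solution $(w_\Lambda)$, and the second equation gives $W(M,\tau)$.
\end{proof}

\subsection{Gluing along cliques}\label{sec:sums}

The \textbf{shallow vortex grid} of order $h$ is the product of a $4h$-cycle and an $h$-vertex path, with the chords $\{4i-3,4i-1\}$ and $\{4i-2,4i\}$ added to one boundary cycle for $1\leq i\leq h$. It belongs to $\Sv$.

Conversely, every graph in $\Sv$ is a minor of a shallow vortex grid. To see this, take a drawing with all crossings on the unbounded face. Enclose each crossing in a small disk, subdivide the edges where they leave it, and join these disks to infinity by disjoint corridors. What remains is a plane graph in a disk, with each quadruple of new vertices consecutive on the boundary. Approximating its drawing in a fine grid exhibits it as a minor of a large cylindrical grid, with each quadruple routed to the ends of one pair of crossing chords.

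Recall that the \textbf{torso} of a bag in a tree decomposition is the subgraph induced on the bag, with its intersections with neighboring bags made into cliques. We need the following structure theorem.

\begin{theorem}[\cite{TW}]\label{structure}
For each $h$ there are constants $a$ and $g$ and a polynomial-time algorithm which, given a graph with no shallow vortex grid of order $h$ as a minor, finds a tree decomposition in which each torso has Euler genus at most $g$ after at most $a$ vertices are deleted.
\end{theorem}

For a bag $\beta$ we write $X_\beta$ for the deleted set and $H_\beta$ for the rest of the torso.

\begin{lemma}\label{noK4}
After increasing $a$ by $4(g+1)$, we may assume that no $H_\beta$ has $K_4$ as a subgraph.
\end{lemma}

\begin{proof}
We add edges so that, throughout the construction, neighboring bags meet in cliques and each vertex of $X_\beta$ is adjacent to all other vertices of $\beta$. This changes no $H_\beta$, since two nonadjacent vertices then share at most one bag.

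Suppose a clique, possibly empty, separates $H_\beta$ into nonempty sets $Y_1$ and $Y_2$. Split $\beta$ into the two neighboring bags $\beta\setminus Y_1$ and $\beta\setminus Y_2$, both with deleted set $X_\beta$. Each old neighbor meets $\beta$ in a clique, so it can be attached to one of them. This step reduces the number of pairs of vertices that share a bag, so it occurs at most $|V|^2$ times.

Suppose $H_\beta$ has no separating clique but contains a copy $K$ of $K_4$. Move $K$ into $X_\beta$. We claim that this either empties $H_\beta$ or lowers its Euler genus, so that it occurs at most $g+1$ times in the history of any bag. Embed the connected graph $H_\beta$ with minimum Euler genus. No triangle of $K$ separates the graph, so a triangle that separates the surface must bound a face. If all four triangles do, their faces form the whole surface and $H_\beta=K$. Otherwise we cut the surface along a nonseparating triangle and cap the boundary with disks. This embeds $H_\beta-K$ in a surface of smaller Euler genus.
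\end{proof}

The recursion below follows the scheme used for perfect matchings in \cite{TW}. It works for linkage sums because $\Phi$ is injective on three vertices.

\begin{theorem}\label{glue}
Fix $h$ and $p$. If $M$ is a positive definite rational matrix supported on a graph with no shallow vortex grid of order $h$ as a minor, and $\tau$ has at most $p$ pairs, then $W(M,\tau)$ is computable in polynomial time.
\end{theorem}

\begin{proof}
Take the decomposition from Lemma~\ref{noK4}, add the terminals to every bag and every $X_\beta$, and choose a root. Let $S_\beta$ be the intersection of $\beta$ with its parent, or the set of terminals if $\beta$ is the root. Since $S_\beta\setminus X_\beta$ is a clique of $H_\beta$, it has at most three vertices, and we move them into $X_\beta$. All the sets $S_\beta\subseteq X_\beta$ have bounded size.

Let $U_\beta$ consist of the vertices outside $S_\beta$ that lie in $\beta$ or its descendants. Let $M^\beta$ keep the entries of $M$ with at least one index in $U_\beta$, and put $T_\beta=\int_{U_\beta}E(M^\beta)$. This is a combination of the boundedly many diagrams on $S_\beta$. Its coefficients are linkage sums, so they have polynomially many bits. At the root, $W(M,\tau)$ is the coefficient of $\tau$ in $E(M[S_\beta])\,T_\beta$. We compute the $T_\beta$ from the leaves upward, using
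\begin{equation}\label{recursion}
T_\beta=\int_{\beta\setminus S_\beta}E(M')\prod_{\text{children }\gamma}T_\gamma\,,
\qquad\text{where } M'=M^\beta[\beta]\,.
\end{equation}

Put $X=X_\beta$, and write $T_\gamma=T_\gamma^0+T_\gamma^1$, where $T_\gamma^0$ contains the diagrams of degree $0$ at every vertex of $X$. Then $T_\gamma^0$ is obtained by deleting the rows and columns in $X$ from $M^\gamma$ before integrating. It involves only $S_\gamma\setminus X$, which is a clique of $H_\beta$ and so has at most three vertices. The matrix $M[U_\gamma]$ is invertible, so \eqref{gauss} and Lemma~\ref{kernel} give the exact identity
\[
T_\gamma^0=\det M[U_\gamma]\times E(L_\gamma)\,,
\]
where $L_\gamma$ is a Schur complement indexed by $S_\gamma\setminus X$.

Also write $E(M')=E(M'[\beta\setminus X])\exp(\xi)$, where $\xi$ is the sum of the terms that involve $X$. Each diagram in $\xi$ or in some $T_\gamma^1$ has positive degree on $X$, so a nonzero product contains at most $2|X|$ of them. The integrand of \eqref{recursion} therefore expands into polynomially many terms of the form
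\[
\text{(known scalar)}\times D\times E\Big(M'[\beta\setminus X]+\sum_{\gamma\notin J}L_\gamma\Big),
\]
where $J$ is the set of children for which we chose $T_\gamma^1$, and $D$ is a diagram involving boundedly many vertices. The matrix here is supported on $H_\beta$. A diagram from the last factor survives the integration only if it is full at every vertex of $H_\beta$ not involved in $D$. There are boundedly many such diagrams, each with boundedly many chords, and Theorem~\ref{surface} gives their coefficients.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (a) follows from \eqref{allminors} and Lemma~\ref{span}, and part (c) from Lemma~\ref{allhard}. In part (b) the class $\Cl$ omits some shallow vortex grid, so it suffices to express $Z_k[\sigma]$ in terms of the linkage sums in Theorem~\ref{glue}.

Given a subgraph counted by $Z_k[\sigma]$, repeatedly delete leaves that are not nodes, and call the result its \textbf{core}. The subgraphs with core $C$ have total weight equal to the weight of $C$ times $\det\Delta[V\setminus V(C)]$. Let $B$ consist of the nodes and the vertices of degree at least three in $C$. We have $\sum_{v\in C}(\deg_Cv-2)\leq2k$, and only nodes contribute negative terms. So $|B|$ and the number of edges of $C$ meeting $B$ are both $O(n+k)$.

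We sum over the polynomially many choices of $B$ and of these edges. Let $B'$ be $B$ together with the other vertices that meet two chosen edges. Let the terminals be the vertices outside $B$ that meet exactly one. The rest of the core is a system of disjoint paths in $\G-B'$ that pairs the terminals. Its pairing $\tau$, together with the chosen edges, determines whether the result is a core with the required $B$, $k$, and $\sigma$. Each valid $\tau$ contributes the weight of the chosen edges times $W(\Delta[V\setminus B'],\tau)$. This matrix is positive definite, since $\G$ is connected and $B'$ is nonempty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{slab}]
Replace each vertex of degree $d$ by a path with $d+1$ vertices and conductances $y$, and attach the original edges to its last $d$ vertices, one to each. If the vertex was a node, use the first vertex of the path as the node. The terms of $F$ that use all the new edges give $F$ for the original graph. By Theorem~\ref{main} and Lemma~\ref{stretch}, $F$ is therefore \#P-hard on unweighted graphs of maximum degree three whose nodes are leaves.

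A graph of maximum degree three with $m$ edges can be drawn in $\ZZ^2$ with its edges as lattice paths of length $O(m)$, meeting only at their ends and at transversal crossings: put the vertices on one row and give each edge its own row. Magnify the drawing by an even factor $R=Cm$, where $C$ is a large constant. At each crossing, lift one path over the other on a bridge of height two. Every path now has even length $O(mR)$, and runs beside an empty square of side proportional to $R$ that is reserved for it. Comb-shaped detours in this square add any even length up to $cR^2$ while keeping the path induced, where $c>0$ is an absolute constant.

So for each even $\ell$ between $cR^2/2$ and $cR^2$, replacing every edge by a path of length $\ell$ gives a slab graph. There are more than $m$ such values of $\ell$, and we recover $F$ by interpolating as in Lemma~\ref{stretch}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lerw}]
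The loop-erased walk has the law of the path from $s$ to $r$ in a random spanning tree \cite{Pem}. We may assume that $s,v_1,\dots,v_j,r$ are distinct. Deleting the edge by which this path enters each $v_i$ shows that the trees in which it visits $v_1,\dots,v_j$ in order have total weight
\[
\sum_{u_1\sim v_1,\dots,u_j\sim v_j}c_{u_1v_1}\cdots c_{u_jv_j}\;Z[s,u_1|v_1,u_2|\cdots|v_j,r]\,.
\]
Here a part may be a singleton, and terms with overlapping parts are omitted. Theorem~\ref{main}(b) now gives the algorithm.

For hardness, take an unweighted graph $\G$ with four nodes, and add a vertex $v$ adjacent to nodes $2$ and $3$. The number of spanning trees whose path from $1$ to $4$ visits $v$ is $Z[12|34]+Z[13|24]$, which together with \eqref{differences} determines $Z[12|34]$. If $\G$ is admissible, the new graph is a subgraph of $\G^*$ and lies in $\Sv$, so Theorem~\ref{four} applies. If $\G$ has maximum degree three and its nodes are leaves, the new graph also has maximum degree three. By the previous proof it has a uniform subdivision that is a slab graph, and uniform subdivision does not change the probability.
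\end{proof}

\section{Open problems}

The degree of the polynomial in Theorem~\ref{main}(b) grows with the number of nodes. For planar graphs, can $Z[\sigma]$ be computed in time $f(n)\,|V|^{O(1)}$ for some function $f$?

Sampling spanning trees estimates the intensity of loop-erased random walk to within a small additive error. Can $Z[12|34]$ be approximated in polynomial time to within a small relative error, on every weighted graph?

Our hardness results concern the worst case over finite graphs, and do not exclude closed forms on a particular lattice. Is there one for the sandpile density of $\ZZ^3$? In the plane, can the Pfaffian of section~\ref{sec:surface} be used to find the exact probability that loop-erased random walk on $\ZZ^2$ visits two given distant vertices?

\end{document}
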